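\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2cm]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{remark}{Remark}
\def\R{\mathbb R}
\def\e{\varepsilon}
\def\p{\partial}
\def\cF{\mathcal F}
\def\cG{\mathcal G}
\def\cL{\mathcal L}
\def\cM{\mathcal M}
\def\cO{\mathcal O}
\def\cV{\mathcal V}
\def\cX{\mathcal X}
\def\re{\operatorname{Re}}
\def\im{\operatorname{Im}}

\title{Solitary water waves and their reflections:\\ inelasticity of overtaking collisions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In this paper we prove that two small solitary water waves that travel in the same direction cannot collide elastically. We work with the full Euler equations for two-dimensional irrotational gravity waves over a flat bottom. To leading order, such a collision is described by an exact two-soliton of the Korteweg-de Vries (KdV) equation. We show that, nevertheless, a global solution with bounded Sobolev norms that is asymptotic to the two waves in the past must leave part of its energy behind. We only require that the two speeds are distinct and close to the speed of long linear waves. The ratio of the amplitudes is arbitrary, and no rate of convergence is assumed. The obstruction is a long wave that is emitted in the opposite direction. We detect it by trying to slave the left-moving part of the flow to the right-moving part.
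\end{abstract}

\noindent{\bf Keywords:} Water waves, Solitary waves, Inelastic collisions, Quasi unidirectional waves.

\section{Introduction}

In 1834 Scott Russell followed a single hump of water along a canal, and saw it travel without changing its form. Such solitary waves are now known to be exact solutions of the Euler equations with a free surface \cite{Bea,FH}. Among small waves the taller ones are faster, and so one wave can overtake another. For the Korteweg-de Vries (KdV) equation, which approximates the Euler equations for long and low waves, Zabusky and Kruskal \cite{ZK} discovered that this collision is elastic: both waves emerge with their original shape, and nothing else is produced. A solution with this behaviour is called a pure two-soliton. Whether the Euler equations themselves possess such solutions is an old question. We refer to \cite{CGHHS} for its history.

The expected answer is negative, but the effect is tiny. Overtaking collisions have been studied by formal expansions \cite{HK,Kod,ZS} and numerically \cite{CGHHS,FR}. The normal form computations in \cite{HK} and the simulations in \cite{CGHHS} both point to a nonzero defect. On the rigorous side, the KdV approximation was justified in \cite{Cra,SW} and its first correction in \cite{Bam,Wri}. These results bound the defect from above, on finite time intervals. Solutions that converge to a sum of solitary waves in one direction of time were constructed, for strong surface tension, in \cite{MRT}. Inelasticity has been proved for scalar model equations, namely for generalised KdV equations \cite{MM11a,MM11b,MM15,Mun} and for the BBM equation \cite{MMM}, under restrictions on the ratio of the speeds. To our knowledge, the case of overtaking waves in the Euler equations has remained open.

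Our starting point is the work of Gallone, Ponno and Rink \cite{GPR} on the Fermi-Pasta-Ulam-Tsingou (FPUT) chain. These authors describe quasi unidirectional waves by slaving one Riemann invariant to the other. They compute the slaving relation to second order, and reduce the asymptotic integrability of the resulting dynamics to the vanishing of one explicit number. Here we use the slaving relation itself as a test. A pure two-soliton radiates nothing, so it should be quasi unidirectional. The mass of its left-moving part is conserved, whereas the second order of the slaving relation forces this mass to vary during the collision. The difference must be carried off by a free wave that travels to the left. (A mass balance of this kind is familiar from the reflection of a solitary wave by a sloping bottom \cite{KN}.)

To turn this into a proof, we observe that the emission starts long before the collision, when the fast wave runs into the exponential tail of the slow one. At this stage it is governed by a linear equation, and measured by a reflection coefficient. The reflected wave gives the solution a tail that is incompatible with an elastic outcome. The idea of reading off inelasticity from a tail is due to Martel and Merle \cite{MM15}. We also rely on their monotonicity method \cite{MM01}, on exponential weights as in \cite{PW}, and on the linear stability theorem of Pego and Sun \cite{PS}. Our conclusion is that
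\begin{center}
\emph{a small solitary wave that overtakes another one always emits a wave in the opposite direction,\\ and for this reason the collision is never elastic.}
\end{center}

Here is the plan of the paper. Section \ref{sec:main} contains the equations and our main result, Theorem \ref{thm:main}. In Section \ref{sec:weights} we collect weighted estimates for the water wave equations, and in Section \ref{sec:solitary} we study the flow near one solitary wave. In Section \ref{sec:reflection} we define the reflection coefficient, state in Theorem \ref{thm:refl} that it does not vanish, and deduce Theorem \ref{thm:main}. The proof of Theorem \ref{thm:refl} occupies Section \ref{sec:proof}.

\section{Formulation of the main result}\label{sec:main}

We normalise gravity and the undisturbed depth to one. The fluid occupies the region $-1<z<\eta(t,x)$, $x\in\R$. Its velocity potential $\Phi$ is harmonic, with $\Phi_z=0$ at the bottom. Let $\psi$ be the trace of $\Phi$ on the surface, and put
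$$q:=\psi_x\,,\qquad \cG(\eta)q:=(\Phi_z-\eta_x\Phi_x)|_{z=\eta}\,.$$
In terms of $U=(\eta,q)$ the water wave equations read \cite{Lan}
\begin{equation}\label{eq:ww}
U_t=\cF(U):=\left(\cG(\eta)q\,,\ -\p_x\Big[\eta+\frac{q^2}{2}-\frac{(\cG(\eta)q+\eta_xq)^2}{2(1+\eta_x^2)}\Big]\right).
\end{equation}
They are reversible: if $U(t,x)$ is a solution, then so is $U(-t,-x)$. We call a solution \emph{regular} if it is defined for all $t\in\R$, is continuous and bounded with values in $H^m(\R,\R^2)$ for every $m$, and satisfies $|\eta|\le\frac12$.

For $c>1$ close to $1$, we denote by $Q_c(x-ct)$ the small even solitary wave of speed $c$. Its properties are recalled in Section \ref{sec:solitary}.

\begin{theorem}\label{thm:main}
There is a $c_*>1$ with the following property. Let $1<c_1<c_2<c_*$ and $x_1,x_2\in\R$, and let $U$ be a regular solution of \eqref{eq:ww} for which
\begin{equation}\label{eq:in}
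\lim_{t\to-\infty}\big\|U(t)-Q_{c_1}(\cdot-c_1t-x_1)-Q_{c_2}(\cdot-c_2t-x_2)\big\|_{L^2(\R)}=0\,.
\end{equation}
Then
\begin{equation}\label{eq:out}
\limsup_{t\to+\infty}\|U(t)\|_{L^2(x\le c't)}>0\qquad\text{for every }c'>1\,.
\end{equation}
In particular, $U$ is not asymptotic in $L^2$, as $t\to+\infty$, to a finite sum of solitary waves with speeds larger than $1$, whatever their number and size. Hence there is no regular pure two-soliton with speeds $c_1$ and $c_2$.
\end{theorem}

\begin{remark}
Theorem \ref{thm:main} is a nonexistence result. We do not claim that a solution with the behaviour \eqref{eq:in} stays regular forever. Nor do we give a quantitative lower bound in \eqref{eq:out}, or decide whether the part that is left behind contains left-moving solitary waves.
\end{remark}

\begin{remark}\label{rem:fput}
The following formal computation motivates the proof, but is not used in it. In the notation of \cite{GPR}, and with the averages omitted, the slaving relation for the FPUT chain found there gives
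$$\int V=-\frac{h^2}{16}\int\Big(U^2+\frac{h^2}{24}U_x^2\Big)-\frac{h^4}{768}\int\big(U_x^2-2U^3\big)+\frac{h^4}{64}\Big(\frac23-\frac{\beta}{\alpha^2}\Big)\int U^3+O(h^6)\,.$$
The left hand side is conserved, and to this order so are the first two integrals on the right. The last integral varies during a collision. Thus slaving must fail unless $\beta$ takes the Toda value $\frac23\alpha^2$. For water waves, the role of the last coefficient is played by the number $12$ in \eqref{eq:twelve} below.
\end{remark}

\section{Weighted estimates for the water wave equations}\label{sec:weights}

For $b\in\R$, let $H^m_b$ be the space with norm $\|f\|_{m,b}:=\|e^{bx}f\|_{H^m}$, and let $H^\infty_b:=\bigcap_mH^m_b$. We write $\|f\|_b\lesssim\rho(t)$ if $\|f\|_{m,b}\le C_m\rho(t)$ for all $m$. Likewise, $\|Tf\|_{b'}\lesssim\|f\|_b$ means that every norm on the left is bounded by some norm on the right. We write $f=\cO(\rho)$ if $|\p_x^mf|\le C_m\rho$ pointwise for all $m$. Constants may depend on the speeds and on the solution, but never on time. Let $I_j:=[j,j+1]$. By interpolation,
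\begin{equation}\label{eq:interp}
f=\cO(1)\quad\Longrightarrow\quad\|f\|_{H^m(I_j)}\le C_{m,\theta}\|f\|_{L^2(I_j)}^{\theta}\quad\text{for all }m\text{ and }0<\theta<1\,.
\end{equation}

We first note that $\cF$ is almost local. Suppose that $\eta=\cO(1)$ and $|\eta|\le\frac34$, and let $D_j$ be the part of the fluid over $I_j$. Then
\begin{equation}\label{eq:local}
\|\cG(\eta)q\|_{H^m(I_j)}+\|\nabla\Phi\|_{H^m(D_j)}\le C_m\sum_ie^{-|i-j|/2}\|q\|_{H^m(I_i)}\,.
\end{equation}
Indeed, if we normalise $\psi(j)=0$, then $|\psi|\le CM\cosh\frac{x-j}2$, where $M$ is the sum on the right. Comparison with the harmonic function $\cosh\frac{x-j}{2}\cos\frac{z+1}{2}$ gives $|\Phi|\le CM$ near $D_j$, and local elliptic regularity gives \eqref{eq:local}. This also defines $\cG(\eta)$ on functions of small exponential growth.

The vertical and horizontal velocities at the surface are
$$B=\frac{\cG(\eta)q+\eta_xq}{1+\eta_x^2}\,,\qquad V=q-B\eta_x\,,$$
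and the derivative of $\cG(\eta)q$ with respect to $\eta$ in the direction $\zeta$ is $-\cG(\eta)(B\zeta)_x-(V\zeta)_x$, see \cite{Lan}. All derivatives of $\cF$ are therefore built from products, from $\p_x$ and from $\cG(\eta)$. Repeated use of \eqref{eq:local} shows that for $U=\cO(1)$ with $|\eta|\le\frac34$, for $n\le3$ and for a suitable $m'$,
\begin{equation}\label{eq:multi}
\big\|\cF^{(n)}(U)[f_1,\dots,f_n]\big\|_{H^m(I_j)}\le C_m\prod_{l=1}^n\sum_ie^{-|i-j|/8}\|f_l\|_{H^{m'}(I_i)}\,.
\end{equation}
Thus \emph{Taylor remainders of $\cF$ can be estimated like pointwise products}, in the sense of $\cO$ as well as in the spaces $H^\infty_b$, as long as the weights vary at an exponential rate of at most $\frac1{10}$. This will always be so when $c_*$ is close to $1$. Combining \eqref{eq:multi} with \eqref{eq:interp} for $\theta=\frac34$, we also obtain an estimate without loss of derivatives:
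\begin{equation}\label{eq:tame}
\|\cF''(U)[f,f]\|_{m,b}\le C_m\|f\|_{L^\infty}^{1/2}\|f\|_{0,b}\qquad\text{if }f=\cO(1)\,.
\end{equation}

Next we consider the linearisation $\cF'(0)(\eta,q)=-\p_x(g(\p_x)q,\eta)$ at the state of rest. Here
\begin{equation}\label{eq:g}
g(\omega):=\frac{\tan\omega}{\omega}=\sum_{n\ge0}\frac{2}{(n+\frac12)^2\pi^2-\omega^2}\,.
\end{equation}
Let $\omega=b+i\xi$ with $|b|\le1$. The series shows that $\re g(\omega)>0$, so we can define $s(\omega):=\sqrt{g(\omega)}$. The function $s(b)=1+\frac16b^2+\dots$ is even, and increasing for $b>0$. We claim that
\begin{equation}\label{eq:symbol}
|\re(\omega s(\omega))|\le|b|s(b)\,,\quad\text{with strict inequality if }b\xi\ne0\,.
\end{equation}
We may take $b>0$. By \eqref{eq:g} we have $|s(\omega)|\le s(b)$, strictly if $\xi\neq0$, and $\xi\im s(\omega)\ge0$. This gives the upper bound. Moreover $\re(\omega s(\omega))$ stays positive, because $\omega$ and $\tan\omega$ both lie in the open right half plane.

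The Riemann invariants $\eta\pm s(\p_x)q$ diagonalise $\cF'(0)$, with symbols $\mp\omega s(\omega)$. In a frame that moves with speed $c$, the linearisation is $\cL^0_c:=c\p+\cF'(0)$, and \eqref{eq:symbol} gives
\begin{equation}\label{eq:free}
\|e^{t\cL_c^0}f\|_b\lesssim e^{(|b|s(b)-bc)t}\|f\|_b\qquad(t\ge0,\ |b|\le1)\,.
\end{equation}
Because the symbols are analytic, $e^{t\cL_c^0}f$ does not depend on the weight in which it is computed.

The last result of this section adapts the monotonicity argument of \cite{MM01} to the energy of water waves.

\begin{theorem}\label{thm:mono}
Let $U$ be a regular solution, let $J$ be either $(-\infty,0]$ or $\R$, and let $x_*$ be a Lipschitz function on $J$ with $\dot x_*\ge c'>1$. Assume that
$$\lim_{R\to\infty}\ \sup_{t\in J}\|U(t)\|_{L^2(x\ge x_*(t)+R)}=0\,.$$
Then $U=\cO(e^{-\delta(x-x_*(t))})$ on $J$, for some $\delta>0$.
\end{theorem}

\begin{proof}
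We normalise $\Phi$ so that $\Phi_t=-\eta-\frac12|\nabla\Phi|^2$ on the surface. The energy density $\mathsf e:=\frac12\eta^2+\frac12\int_{-1}^\eta|\nabla\Phi|^2dz$ then satisfies $\mathsf e_t=\p_x\int_{-1}^\eta\Phi_t\Phi_x\,dz$. By interpolation and \eqref{eq:local}, the energy in $x\ge x_*(t)+R$ tends to zero as $R\to\infty$, uniformly in $t$. As in \eqref{eq:interp}, the functions $\eta$ and $\nabla\Phi$ and their spatial derivatives are bounded over $I_j$ by $C(\int_{I_j}\mathsf e)^{2/5}$.

Fix $c''\in(1,c')$. For $t\le t_0\in J$, $L>0$ and a small $\nu>0$, put
$$\chi(t,x):=\big(1+e^{-\nu(x-x_*(t_0)-L-c''(t-t_0))}\big)^{-1},$$
so that $|\chi_{xx}|\le\nu\chi_x$ and $|\chi_{xxx}|\le\nu^2\chi_x$. Then
$$\frac{d}{dt}\int\chi\mathsf e\le-c''\int\chi_x\mathsf e+\frac12\iint\chi_x\big(|\nabla\Phi|^2+\Phi_t^2\big)\,.$$
The function $\Theta:=\frac12\chi_x\big((1+\eta)^2-(1+z)^2\big)\geq0$ vanishes on the surface, and
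$$-\Delta\Theta=\chi_x\big(1+O(\nu^2+|\eta_x|+|\eta_{xx}|)\big)\,.$$
Since $\Phi_t^2$ is subharmonic, and both $\Theta$ and $\Phi_t^2$ satisfy the Neumann condition at the bottom, Green's formula gives
$$\iint\Phi_t^2\,(-\Delta\Theta)\le\int\chi_x(1+\eta)(1+\eta_x^2)\Big(\eta+\frac12|\nabla\Phi|^2\Big)^2\Big|_{z=\eta}dx\,.$$
Over $I_j$, the integrand on the right is at most $\chi_x\big(\eta^2+C(\int_{I_j}\mathsf e)^{6/5}\big)$. If $\nu$ is small and $R$ is large, all error terms from the region $x\ge x_*(t)+R$ are therefore absorbed by $(c''-1)\int\chi_x\mathsf e$. In the remaining region all densities are bounded, so that
$$\frac{d}{dt}\int\chi\mathsf e\le C\int_{x\le x_*(t)+R}\chi_x\le Ce^{-\nu L-\nu(c'-c'')(t_0-t)}\,.$$
Since $\int\chi\mathsf e\to0$ as $t\to-\infty$, the energy in $x\ge x_*(t_0)+L$ at time $t_0$ is at most $Ce^{-\nu L}$. This proves the theorem with $\delta=2\nu/5$.
\end{proof}

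\section{The flow near a solitary wave}\label{sec:solitary}

Let $y=x-ct$, and define $\kappa=\kappa(c)>0$ and $\e$ by
$$s(\kappa)=c\,,\qquad\kappa=2\e\,,\qquad\text{so that}\quad c=1+\tfrac23\e^2+O(\e^4)\,.$$
The fluid domain of a solitary wave is the conformal image of a strip of unit width. This parametrises the surface as $(y(\alpha),w(\alpha))$, with $w$ even, $y$ odd, and
\begin{equation}\label{eq:conformal}
y_\alpha=1+g(\p_\alpha)^{-1}w\,,\qquad(c^2-2w)(y_\alpha^2+w_\alpha^2)=c^2\,,\qquad q=c(1-1/y_\alpha)\,.
\end{equation}
We put $X=\e\alpha$, $w=\e^2W(X)$, $S(X):=\operatorname{sech}^2X$ and $W_0:=\frac43S$. The linearisation of \eqref{eq:ww} at $Q_c$ is
$$\cL_c:=c\p_y+\cF'(Q_c)=\cL_c^0+\cV_c\,.$$
In terms of $\zeta=\dot\eta$ and $\phi=\dot\psi-B\dot\eta$, where the dots denote variations, it reads \cite{Lan,PS}
\begin{equation}\label{eq:lin}
\zeta_t=\big((c-V)\zeta\big)_y+\cG(\eta)\phi_y\,,\qquad\phi_t=(c-V)\phi_y-\mathfrak a\zeta\,,\qquad\mathfrak a:=1-(c-V)B_y\,.
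\end{equation}
We use two known results, which hold for all $c>1$ close to $1$.
\begin{itemize}
\item[(S1)] \emph{Existence} \cite{Bea,FH,PS}. For some $\delta>0$ and all $n$, we have $\sup_Xe^{\delta|X|}|\p_X^n(W-W_0)|\to0$ as $\e\to0$. Locally, $c\mapsto Q_c$ is of class $C^1$ with values in $H^\infty_b$, $|b|<\kappa$.
\item[(S2)] \emph{Linear stability} \cite{PS}. For some $a=a(c)\in(0,\kappa)$, system \eqref{eq:lin} generates a $C_0$-semigroup on $H^0_a\times H_a^{1/2}$. Zero is an isolated eigenvalue of the generator, with a two-dimensional generalised eigenspace given by $\p_yQ_c$ and $\p_cQ_c$. The semigroup decays exponentially on the kernel of the corresponding spectral projection $\Pi$.
\end{itemize}
If $(\zeta,\phi)$ and the right hand sides of \eqref{eq:lin} lie in $H^m_a$, then by \eqref{eq:local} first $\phi$, and then $\zeta$, lies in $H_a^{m+1}$. The graph norms of the powers of the generator thus define the topology of $H^\infty_a$. Moreover $\p_y$ is invertible on this space. Hence, in the variables $(\eta,q)$ and for some $\nu>0$,
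\begin{equation}\label{eq:PS}
\|e^{t\cL_c}(1-\Pi)f\|_a\lesssim e^{-\nu t}\|f\|_a\,,\qquad\|e^{t\cL_c}f\|_a\lesssim(1+t)\|f\|_a\,.
\end{equation}

We also need the precise tails of the wave. For $j=0,1$, let $\cX_j$ be the Fr\'echet space of functions $f(X)$ with finite seminorms $\sup_X(1+|X|)^{-j}e^{2|X|}|f^{(n)}(X)|$.

\begin{remark}\label{rem:mult}
Let a symbol $\mathsf m(\omega)$ be analytic and polynomially bounded on $|\re\omega|\le1$, uniformly in any parameters. Then it is a power of $4-\omega^2$ times the Laplace transform of a kernel bounded by $Ce^{-|\alpha|}$. Consequently $\mathsf m(\e\p_X)$ preserves the bounds $\cO((1+|X|)^je^{-b|X|})$ for $|b|\le4$, uniformly for small $\e$. The same holds for the Taylor remainders of $\mathsf m$, so $\mathsf m(\e\p_X)$ may be expanded in powers of $\e$. By \eqref{eq:g}, this applies to $g$, to $1/g$, and to $\mathsf m_\e(\omega):=(\kappa^2-\omega^2)/(c^2-g(\omega))$, for which $\mathsf m_\e(0)=3+O(\e^2)$.
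\end{remark}

\noindent The first two equations in \eqref{eq:conformal} give
$$\big(c^2-g(\p_\alpha)\big)w=g(\p_\alpha)\Big[\frac{2w^2}{c^2-2w}-\frac{c^2}2\big((y_\alpha-1)^2+w_\alpha^2\big)\Big]\,.$$
After applying $\mathsf m_\e(\p_\alpha)$, this becomes
\begin{equation}\label{eq:profile}
(4-\p_X^2)W=f_\e\,,\qquad f_\e=\tfrac92W^2+O(\e^2)\,,
\end{equation}
where $f_\e$ and the remainder decay at twice the rate of $W$. The inverse of $4-\p_X^2$ has the kernel $\frac14e^{-2|X|}$. Starting from (S1) and doubling the rate finitely many times, we find that $W\to W_0$ in $\cX_0$. We also find that $W=\frac14e^{2X}\int e^{-2X'}f_\e\,dX'+\cO(e^{4X})$ for $X\le0$, and the integral is positive for small $\e$. By \eqref{eq:conformal}, $y(\alpha)-\alpha$ is constant up to $\cO(e^{-\kappa|\alpha|})$ on each half line, and for some $\vartheta_c>0$ we have on $\R$
\begin{equation}\label{eq:tail}
Q_c=\cO(e^{-\kappa|y|})\,,\qquad Q_c=\vartheta_c\,e^{\kappa y}(c,1)+\cO(e^{\rho y})\quad\text{for }\kappa\le\rho\le2\kappa\,.
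\end{equation}
In particular, \eqref{eq:multi} shows that
\begin{equation}\label{eq:V}
\|\cV_cf\|_{b'}\lesssim\|f\|_b\qquad\text{if }|b-b'|\le\kappa\,.
\end{equation}

\begin{theorem}\label{thm:semi}
For $0<b\le\frac1{10}$, the equation $u_t=\cL_cu$ is uniquely solvable in $H^\infty_b$ for $t\geq0$. The solution does not depend on the weight, and for some $N$,
$$\|e^{t\cL_c}f\|_b\lesssim(1+t)^Ne^{\gamma t}\|f\|_b\,,\qquad\gamma:=\max\{0,\,b(s(b)-c)\}\,.$$
\end{theorem}

\begin{proof}
For all weights between $a$ and $b$, the exponent in \eqref{eq:free} is at most $\gamma$. Let $*$ denote convolution in time, and put $u_0:=e^{t\cL_c^0}f$ and $u_{j+1}:=e^{t\cL^0_c}*\cV_cu_j$. By \eqref{eq:V}, every step allows us to move the weight by $\kappa$, so $\cV_cu_n$ lies in $H^\infty_a\cap H^\infty_b$ for large $n$. Define $\tilde u:=e^{t\cL_c}*\cV_cu_n$ in $H_a^\infty$, using \eqref{eq:PS}. The identity $\tilde u=e^{t\cL_c^0}*\cV_c(u_n+\tilde u)$ brings $\tilde u$ back to $H^\infty_b$ in finitely many steps. Then $u_0+\dots+u_n+\tilde u$ is a solution, given by the same formula for all weights, and it obeys the stated bound. A solution with zero initial value satisfies $u=e^{t\cL_c^0}*\cV_cu$. It therefore lies in $H^\infty_a$, where it vanishes by (S2).
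\end{proof}

The next theorem produces a rate of convergence from mere convergence.

\begin{theorem}\label{thm:rigid}
For $t\le0$, let $\widetilde U(t)$ be bounded in $H^\infty_b$ for every $0\le b<\kappa$, with $|\tilde\eta|\le\frac58$. Assume that $\widetilde U(t)\to Q_c$ in $L^2$ as $t\to-\infty$, and that
$$\widetilde U_t=c\,\widetilde U_y+\cF(\widetilde U)+f\,,\qquad\|f\|_a\lesssim e^{\sigma t}\,,\quad\sigma>0\,.$$
Then $\|\widetilde U(t)-Q_c\|_{0,a}\le Ce^{\sigma t}$.
\end{theorem}

\begin{proof}
By interpolation, $\widetilde U\to Q_c$ in $H_0^\infty\cap H^\infty_a$. For very negative $t$, the implicit function theorem provides $C^1$ functions $\xi(t)$ and $\gamma(t)$, tending to zero, such that $u:=\widetilde U(t,\cdot+\xi)-Q_{c+\gamma}$ satisfies $\Pi u=0$. We have
\begin{align*}
u_t&=\cL_cu+(\dot\xi-\gamma)\p_yQ_{c+\gamma}-\dot\gamma\,\p_cQ_{c+\gamma}+F\,,\\
F&:=\dot\xi u_y+\cF(Q_{c+\gamma}+u)-\cF(Q_{c+\gamma})-\cF'(Q_c)u+f(t,\cdot+\xi)\,.
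\end{align*}
Fix a large $m$. Applying $\Pi$ gives $|\dot\xi-\gamma|+|\dot\gamma|\le C\|F\|_{m,a}$, while \eqref{eq:multi} and \eqref{eq:tame} give
\begin{equation}\label{eq:F}
\|F\|_{m,a}\le C(|\dot\xi|+|\gamma|)\|u\|_{m',a}+C\|u\|_{L^\infty}^{1/2}\|u\|_{0,a}+Ce^{\sigma t}\,.
\end{equation}
It follows that $M(t):=\sup_{t'\le t}\|F(t')\|_{m,a}$ tends to zero. Duhamel's formula from $t=-\infty$ and \eqref{eq:PS} yield $\|u\|_{0,a}\le CM$, and hence $\|u\|_{m',a}\le CM^{3/4}$ by interpolation. For $L\ge1$ we have
$$\xi(t)-\xi(t-L)=L\gamma(t)+O(L^2M(t))\,.$$
Since $\xi$ is bounded, optimising over $L$ gives $|\gamma|\le CM^{1/2}$. Now \eqref{eq:F} implies $M\le CM^{5/4}+o(1)M+Ce^{\sigma t}$, so that $M\le Ce^{\sigma t}$. Integrating $\dot\gamma$ and then $\dot\xi$ from $-\infty$ gives $|\gamma|+|\xi|\le Ce^{\sigma t}$, and the theorem follows.
\end{proof}

\section{A reflection theorem}\label{sec:reflection}

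Let $1<c_1<c_2<c_*$, and put
$$\kappa_j:=\kappa(c_j)\,,\qquad d:=c_2-c_1\,,\qquad\lambda:=\kappa_1d\,,\qquad y:=x-c_2t\,,\qquad y_1:=x-c_1t=y+dt\,.$$
We write $\cL=\cL^0+\cV$ for the linearisation at the fast wave. By \eqref{eq:tail}, the rear tail of the slow wave is a multiple of $e^{\lambda t}Z_{\rm in}(y)$, where $Z_{\rm in}:=e^{\kappa_1y}(c_1,1)$ satisfies $\cL^0Z_{\rm in}=\lambda Z_{\rm in}$. The response of the fast wave to this tail is
\begin{equation}\label{eq:Z}
Z:=Z_{\rm in}+Z_{\rm sc}\,,\qquad Z_{\rm sc}:=\int_0^\infty e^{-\lambda t}e^{t\cL}\,\cV Z_{\rm in}\,dt\,.
\end{equation}
By Theorem \ref{thm:semi} we have $Z_{\rm sc}\in H^\infty_b$ for $0<b<\kappa_2-\kappa_1$, and $\cL Z=\lambda Z$. Moreover $\cV Z\in H^\infty_b$ for $-\kappa_2<b<\kappa_2-\kappa_1$.

A free left-moving wave $e^{b(x+s(b)t)}$ grows in the frame of the fast wave at the rate
$$\Lambda(b):=b\,(c_2+s(b))\,.$$
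Let $\beta>0$ be the solution of $\Lambda(\beta)=\lambda$, so that $2\beta<\lambda<\kappa_1$. We measure the left-moving part of a pair $f=(f_1,f_2)$ by
$$\langle f\rangle_b:=\int_\R e^{-by}\big(f_1-s(b)f_2\big)\,dy\,,\qquad\text{for which}\quad\langle\cL^0f\rangle_b=\Lambda(b)\langle f\rangle_b\,.$$

\begin{theorem}\label{thm:refl}
If $c_*$ is sufficiently close to $1$, then the reflection coefficient $r(c_1,c_2):=\langle\cV Z\rangle_\beta$ is nonzero for all $1<c_1<c_2<c_*$.
\end{theorem}

\noindent This theorem is proved in Section \ref{sec:proof}. We first show how it implies our main result.

\begin{proof}[Proof of Theorem \ref{thm:main}]
Suppose that $\|U(t)\|_{L^2(x\le c't)}\to0$ as $t\to+\infty$, for some $c'>1$. After translating $x$ and $t$, and decreasing $c'$, we may assume that $x_1=x_2=0$. Put
$$R_1:=Q_{c_1}(y_1)\,,\qquad R_2:=Q_{c_2}(y)\,,\qquad v:=U-R_1-R_2\,.$$
We apply Theorem \ref{thm:mono} twice. First we apply it to $U$ on $t\le0$, with $x_*=c_1t$. Then we apply it to $U(-t,-x)$ on $\R$, with $x_*=c't$ for $t\le0$ and $x_*=c_2t$ for $t\ge0$. This gives a $\delta>0$ such that
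\begin{equation}\label{eq:apriori}
U=\cO(e^{-\delta y_1})\ \text{ and }\ U=\cO(e^{\delta y})\ \text{ for }t\le0\,,\qquad U=\cO(e^{\delta x})\ \text{ for }t\ge0\,.
\end{equation}
The rest of the proof has four steps. In the first three, $t\le0$.

\medskip\noindent\emph{Step 1: the tail in front.} In this step norms refer to the variable $y_1$. By \eqref{eq:free}, the flow $e^{t\cL^0_{c_1}}$ decays in $H^\infty_b$ for $0<b<\kappa_1$. Together with \eqref{eq:apriori} this gives
$$U(t)=\int_{-\infty}^te^{(t-t')\cL^0_{c_1}}\big(\cF(U)-\cF'(0)U\big)\,dt'\,.$$
The source is quadratic, so we can repeatedly double the rate of decay. Hence $\|U\|_b\lesssim1$ for all $0\le b<\kappa_1$.

We now apply Theorem \ref{thm:rigid} to $\widetilde U=U-R_2$, with $c=c_1$ and $a=a(c_1)$. The forcing $\cF(U)-\cF(\widetilde U)-\cF(R_2)$ is $\cO(e^{-\kappa_2|y|})$, so that we may take $\sigma=ad$. Therefore $e^{ay}v$ is bounded in $L^2$, and \eqref{eq:interp} gives
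\begin{equation}\label{eq:front}
U-R_1=\cO(e^{-by})
\end{equation}
for $b=a/2$. We claim that \eqref{eq:front} holds for all $0\le b<\kappa_2$. The function $u:=U-R_1$ solves $u_t=\cL_{c_1}u+F$, where $F$ is quadratic in $u$. It decays exponentially as $t\to-\infty$ in small positive weights, so Duhamel's formula from $-\infty$ is valid. If \eqref{eq:front} holds for some $b$, then $\|F\|_{b'}\lesssim e^{b'dt}$ for $0<b'<2b$. If also $b'<\kappa_2$, then $b'(s(b')-c_1)<b'd$, and Theorem \ref{thm:semi} gives $\|u\|_{b'}\lesssim e^{b'dt}$. This implies \eqref{eq:front} for $b'$, and proves the claim.

\medskip\noindent\emph{Step 2: the first interaction term.} In this step and the next, norms refer to the variable $y$. By \eqref{eq:front} we can apply Theorem \ref{thm:rigid} to $U-R_1$, with $c=c_2$ and $a=a(c_2)$. Indeed, the forcing is $\cO(e^{\rho y_1}\min\{1,e^{-by}\})$ for all $0<\rho\le\kappa_1$ and $b<\kappa_2$, and we choose $a+\rho<b$ and $\sigma=\rho d$. With \eqref{eq:interp} we get $v=\cO(e^{(\sigma t-ay)/2})$. For $y\le0$ we take a geometric mean of this bound and the second bound in \eqref{eq:apriori}. It follows that
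\begin{equation}\label{eq:theta}
v=\cO(e^{\theta y_1})\quad\text{and}\quad R_1=\cO(e^{\theta y_1})
\end{equation}
for all small $\theta>0$. We fix such a $\theta$, for which $\kappa_1/\theta$ is an integer and $\kappa_1+\theta<\kappa_2$, and we set $\lambda':=\lambda+\theta d\le2\lambda$.

The equation for $v$ is
\begin{equation}\label{eq:v}
v_t=\cL v+f+\mathcal B_1[R_1,v]+\mathcal B_2[v,v]\,,\qquad f:=\cF(R_1+R_2)-\cF(R_1)-\cF(R_2)\,,
\end{equation}
where $\mathcal B_1$ and $\mathcal B_2$ are integrals of $\cF''$. By Taylor's formula, $f$ is an integral of $\cF''[R_2,R_1]$, and $f-\cV R_1$ is an integral of $\cF'''[R_2,R_1,R_1]$. With $\vartheta:=\vartheta_{c_1}$, it follows from \eqref{eq:tail} that
\begin{equation}\label{eq:f}
\begin{aligned}
f&=\cO(e^{-\kappa_2|y|+\rho y_1})&&\text{for }0\le\rho\le\kappa_1\,,\\
f-\vartheta e^{\lambda t}\cV Z_{\rm in}&=\cO(e^{-\kappa_2|y|+\rho y_1})&&\text{for }\kappa_1\le\rho\le2\kappa_1\,.
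\end{aligned}
\end{equation}
By \eqref{eq:theta}, the two bilinear terms are bounded in $H_b^\infty$ by $e^{\theta dt}\|v\|_{b+\theta}$. Since $v$ decays exponentially in $H_a^\infty$, we may again use Duhamel's formula from $-\infty$ together with Theorem \ref{thm:semi}. Starting from \eqref{eq:front}, we obtain by induction on $\rho=0,\theta,2\theta,\dots,\kappa_1$ that
\begin{equation}\label{eq:rates}
\|v\|_b\lesssim e^{\rho dt}\qquad\text{for }0<b<\kappa_2-\rho\,.
\end{equation}
One more step, now with the second line of \eqref{eq:f} and with \eqref{eq:Z}, gives
\begin{equation}\label{eq:expansion}
\|v-\vartheta e^{\lambda t}Z_{\rm sc}\|_b\lesssim e^{\lambda't}\qquad\text{for }0<b<\kappa_2-\kappa_1-\theta\,.
\end{equation}

\medskip\noindent\emph{Step 3: the tail behind.} We rewrite \eqref{eq:v} as
\begin{equation}\label{eq:vfree}
v_t=\cL^0v+\vartheta e^{\lambda t}\cV Z+F\,,
\end{equation}
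and claim that
\begin{equation}\label{eq:behind}
\|F\|_{-b}\lesssim e^{\lambda't}\quad(0<b<2\beta)\,,\qquad\|v\|_{-b}\lesssim e^{\lambda t}\quad(0<b<\beta)\,.
\end{equation}
The function $F$ consists of four terms. The terms $\cV(v-\vartheta e^{\lambda t}Z_{\rm sc})$ and $f-\vartheta e^{\lambda t}\cV Z_{\rm in}$ obey the first bound by \eqref{eq:V}, \eqref{eq:expansion} and \eqref{eq:f}. So does $\mathcal B_1[R_1,v]$, because it is bounded by $e^{\lambda t}\|v\|_{\kappa_1-b}$, and \eqref{eq:rates} applies with $\rho=\theta$. For $b<\theta$, the remaining term satisfies
$$\|\mathcal B_2[v,v]\|_{-b}\lesssim e^{\theta dt}\|v\|_{\theta-b}\lesssim e^{\lambda't}\,.$$
Thus the first bound in \eqref{eq:behind} holds for small $b$. Duhamel's formula for \eqref{eq:vfree} from $-\infty$ is valid, as one sees in a small positive weight. In $H_{-b}^\infty$ the free flow grows at most at the rate $\Lambda(b)$, which is less than $\lambda$ when $b<\beta$. Hence the first bound at $b<\beta$ implies the second bound at $b$. The second bound at $b$ gives $\|\mathcal B_2[v,v]\|_{-2b}\lesssim e^{2\lambda t}$, and hence the first bound at $2b$. This proves \eqref{eq:behind}.

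Applying $\langle\cdot\rangle_b$ to \eqref{eq:vfree} and integrating, we obtain for $0<b<\beta$ that
$$\langle v(0)\rangle_b=\frac{\vartheta\,\langle\cV Z\rangle_b}{\lambda-\Lambda(b)}+\int_{-\infty}^0e^{-\Lambda(b)t}\langle F\rangle_b\,dt\,.$$
The integral stays bounded as $b\uparrow\beta$, and so do the $\langle Q_{c_j}\rangle_b$. Theorem \ref{thm:refl} therefore shows that
\begin{equation}\label{eq:pole}
|\langle U(0)\rangle_b|\to\infty\qquad\text{as }b\uparrow\beta\,.
\end{equation}

\medskip\noindent\emph{Step 4: positive times.} Now let $t\ge0$, let norms and $\langle\cdot\rangle_b$ refer to the variable $x$, and put $F:=\cF(U)-\cF'(0)U$. We claim that
$$\|U\|_{-b}\lesssim e^{bs(b)t}\quad(0<b<\beta)\,,\qquad\|F\|_{-b}\lesssim e^{bs(b/2)t}\quad(0<b<2\beta)\,.$$
The first bound holds for small $b$ by \eqref{eq:apriori}. The first bound at $b/2$ implies the second at $b$, because $F$ is quadratic. The second bound at $b<\beta$ implies the first at $b$ by \eqref{eq:free}, because $s(b/2)<s(b)$ and because $U(0)\in H^\infty_{-b}$ by \eqref{eq:behind}. This proves the claim.

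We have $\frac d{dt}\langle U\rangle_b=bs(b)\langle U\rangle_b+\langle F\rangle_b$. For small $b>0$, the quantity $\langle U(t)\rangle_b$ is bounded by \eqref{eq:apriori}, and therefore
$$\langle U(0)\rangle_b=-\int_0^\infty e^{-bs(b)t}\langle F\rangle_b\,dt\,.$$
Since $s(b/2)<s(b)$, the integral converges locally uniformly for $b$ in a complex neighbourhood of the interval $(0,2\beta)$, and is analytic there. The left hand side is analytic on $(0,\beta)$. The identity thus holds on all of $(0,\beta)$, and $\langle U(0)\rangle_b$ stays bounded as $b\uparrow\beta$. This contradicts \eqref{eq:pole}.
\end{proof}

\section{Proof of Theorem \ref{thm:refl}}\label{sec:proof}

In this section $c=c_2$, $\kappa_2=2\e$, $\kappa_1=k\e$ with $0<k<2$, and $\lambda=\e^3\ell$. Then
\begin{equation}\label{eq:ell}
\ell=\tfrac16k(4-k^2)\big(1+O(\e^2)\big)\,,\qquad\beta\le C\e^3k(2-k)\,.
\end{equation}
We suppose that $r=0$ along a sequence with $\e\to0$ and $k\to k_*\in[0,2]$, and derive a contradiction in three steps. First we reduce $\cL Z=\lambda Z$ to a scalar equation. Then we carry out the slaving procedure, in dual form, by correcting a free left-moving wave order by order. This yields two orthogonality relations. Finally we show that these relations cannot both hold in the KdV limit. From the second step on, all constants are independent of $\e$ and $k$.

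\paragraph{A scalar equation.}
We have $(\lambda-\cL^0)Z_{\rm sc}=\cV Z$. Under the transform $f\mapsto\int e^{-\omega y}f\,dy$, the operator $\lambda-\cL^0$ acts on the two Riemann invariants as multiplication by $\lambda-\omega(c\mp s(\omega))$. By \eqref{eq:symbol}, the only zero of these symbols in the strip $-\kappa_2<\re\omega\le\beta$ is a simple zero of the second one at $\omega=\beta$. Both symbols grow like $c|\omega|$, so the same is true in a slightly wider strip. The condition $r=0$ says that this zero produces no pole. We can thus shift the contour, and find that $Z_{\rm sc}\in H^\infty_{-\beta'}$ for some $\beta'\in(\beta,\kappa_1)$.

The second component of $\cL Z$ is a total derivative. This provides a potential $\dot\psi$ with the same behaviour at infinity as $Z$, and hence a solution $e^{\lambda t}(\zeta,\phi)$ of \eqref{eq:lin}. We view $\phi$ as a function of $\alpha$, and write $\p$ or a prime for $\p_\alpha$. For some real $\mu\ne0$ we then have
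\begin{equation}\label{eq:phi}
\phi-\mu e^{\kappa_1\alpha}\in H^\infty_b\qquad\text{for }-\beta'\le b<\kappa_2-\kappa_1\,.
\end{equation}
Put $P:=c-2w/c$ and $\Omega(\omega):=\omega\tan\omega$. In the moving frame the velocity potential is $-c\alpha$. Together with \eqref{eq:conformal} and conformal invariance, this gives
$$c-V=Py_\alpha\,,\qquad B=-Pw'\,,\qquad\mathfrak a=1+P(Pw')'\,,\qquad y_\alpha\,\cG(\eta)\phi_y=-\Omega(\p)\phi\,.$$
Eliminating $\zeta$ from \eqref{eq:lin}, we arrive at
\begin{equation}\label{eq:scalar}
\mathbb L\phi:=(\lambda-\p P)A(\lambda-P\p)\phi-\Omega(\p)\phi=0\,,\qquad A:=y_\alpha/\mathfrak a\,.
\end{equation}
We write $\mathbb L=\mathbb L_0+\mathbb W$, where $\m L_0:=(\lambda-c\p)^2-\Omega(\p)$ and $\mathbb W$ is a differential operator with localised coefficients. For $\lambda=0$ the operator $\mathbb L$ reduces to $\p\cM\p$, with $\cM:=AP^2-g(\p)$. The translation mode has $\phi=V$, so that $\p\cM\p V=0$.

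\paragraph{Slaving the left-moving wave.}
Let $s_0:=s(\beta)=1+O(\e^6)$ and $N:=s_0+2w/c$, so that $\lambda-\beta P=\beta N$. The transpose of $\mathbb L$ is obtained by changing the sign of $\lambda$. With $E:=APN$ we find
\begin{equation}\label{eq:T}
\begin{gathered}
\mathbb T:=e^{\beta\alpha}\,\mathbb L^*e^{-\beta\alpha}=\p\cM\p+\beta\mathbb T_1+\beta^2\mathbb T_2\,,\\
\mathbb T_1:=2E\p+E'+\Omega'(\p)\,,\qquad\mathbb T_2:=AN^2-s_0^2-\mathsf m(\p)\p\,.
\end{gathered}
\end{equation}
Here $\mathsf m$ is defined by $\Omega(\omega-\beta)=\Omega(\omega)-\beta\Omega'(\omega)+\beta^2(s_0^2+\omega\mathsf m(\omega))$. It is a symbol as in Remark \ref{rem:mult}.

Let $Y_0$ be a linear combination of $1$ and $V$. Then $\mathbb T_1Y_0$ is odd and localised, so it has an even localised primitive $\p^{-1}\mathbb T_1Y_0$. We shall find a bounded odd function $Y_1$ with
\begin{equation}\label{eq:homol}
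\cM Y_1'=-\p^{-1}\mathbb T_1Y_0\,.
\end{equation}
For $Y:=Y_0+\beta Y_1$ we then have the exact formula
\begin{equation}\label{eq:TY}
\beta^{-2}\,\mathbb TY=\mathbb T_1Y_1+\mathbb T_2Y_0+\beta\mathbb T_2Y_1\,.
\end{equation}

To solve \eqref{eq:homol}, we pass to the variable $X$. The function $W^\sharp:=\e^{-2}(AP^2-c^2)$ tends to $-3W_0=-4S$ in $\cX_0$, so the formal limit of $\e^{-2}\cM$ is
$$\cM_0:=\tfrac13\big(4-\p_X^2-12S\big)\,.$$
Its kernel in $L^2$ is spanned by the odd function $S_X$, and
\begin{equation}\label{eq:M0}
\cM_0W_0=-\tfrac32W_0^2\,,\qquad\cM_0\Sigma=-W_0\,,\qquad\text{where}\quad\Sigma:=S+\tfrac12XS_X\,.
\end{equation}
The equation $\e^{-2}\cM u=f$ is equivalent to
$$u=\mathsf m_\e(\e\p_X)(4-\p_X^2)^{-1}(f-W^\sharp u)\,.$$
It follows from \eqref{eq:g} that
\begin{equation}\label{eq:gap}
c^2-|g(\e\omega)|\ge C^{-1}\min\{1,\e^2(1+|\omega|^2)\}\qquad\text{for }|\re\omega|\le1\,.
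\end{equation}
The multiplier above therefore tends to $3(4-\p_X^2)^{-1}$ in operator norm on each $H^m$. If the functions $f$ are even and tend to $f_*$ in $\cX_0$, then for small $\e$ there are even solutions $u$, and $u\to\cM_0^{-1}f_*$ in each $H^m$. (They are smooth, because $g(\p)$ gains a derivative.) Using the equation once more, we see that they converge in $\cX_1$.

We now compute. Let $O(\e^n)$ stand for $\e^n$ times a function of $X$ that is bounded in $\cX_0$. By \eqref{eq:profile} and \eqref{eq:conformal},
$$w''=4\e^2w-\tfrac92w^2+O(\e^6)\,,\qquad y_\alpha=1+w-\tfrac13w''+O(\e^6)\,,\qquad\mathfrak a=1+w''+O(\e^6)\,.$$
Furthermore $PN=cs_0+\frac43\e^2w-4w^2+O(\e^6)$ and $\Omega'(\omega)=2\omega+\frac43\omega^3+\dots$, whence
$$\p^{-1}\mathbb T_1V=\big(4+\tfrac43\e^2\big)V+\tfrac32w^2+\tfrac43w''+O(\e^6)\,.$$
These relations give the following table.
$$\renewcommand{\arraystretch}{1.35}
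\begin{array}{|l|l|}\hline
\text{Function}&\text{Expansion, up to }O(\e^6)\\\hline\hline
A-1&w-\frac{16}3\e^2w+6w^2\\\hline
V=c-Py_\alpha&w-\frac23\e^2w+\frac12w^2\\\hline
\p^{-1}\mathbb T_11=E-cs_0&w-\frac{10}3\e^2w+2w^2\\\hline
\p^{-1}\mathbb T_1V&4w+4\e^2w-\frac52w^2\\\hline
\end{array}$$
We also have $AN^2-s_0^2=5w+O(\e^4)$. In \eqref{eq:TY}, the leading part of $\mathbb T_1Y_1$ is $4Y_1'$, while $\mathsf m(\p)Y_0'$ and $\beta\mathbb T_2Y_1$ are of higher order. We make two choices for $Y_0$.

For $Y_0=V$, the table and \eqref{eq:M0} give $Y_1'\to4\Sigma$, and therefore
\begin{equation}\label{eq:sixteen}
\beta^{-2}\,\mathbb TY\to16\Sigma\qquad\text{in }\cX_1\,.
\end{equation}
For $Y_0=1-\frac14V$ the terms of first order cancel, and
$$\p^{-1}\mathbb T_1Y_0=\tfrac{21}8w^2-\tfrac{13}3\e^2w+O(\e^6)\,.$$
Now \eqref{eq:M0} gives $\e^{-2}Y_1'\to\frac74W_0-\frac{13}3\Sigma$, and therefore
\begin{equation}\label{eq:twelve}
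\e^{-2}\beta^{-2}\,\mathbb TY\to4\big(\tfrac74W_0-\tfrac{13}3\Sigma\big)+5W_0=12W_0-\tfrac{52}3\Sigma\qquad\text{in }\cX_1\,.
\end{equation}

For both choices we claim that $\int\phi\,e^{-\beta\alpha}\,\mathbb TY\,d\alpha=0$. Write $\Psi:=e^{-\beta\alpha}Y$ and $p:=\phi-\mu e^{\kappa_1\alpha}$, and note that $\mathbb L_0e^{\kappa_1\alpha}=0$ and $\mathbb L_0^*e^{-\beta\alpha}=0$. By \eqref{eq:phi}, the function $e^{-\beta\alpha}p$ decays exponentially in both directions. This is where we use that $r=0$. Hence
$$\int p\,\mathbb L^*\Psi=\int\Psi\,\mathbb Lp=-\mu\int\Psi\,\mathbb We^{\kappa_1\alpha}\,.$$
The function $e^{(\kappa_1-\beta)\alpha}(Y-Y(+\infty))$ also decays exponentially in both directions. Consequently $\int e^{\kappa_1\alpha}\mathbb L_0^*\Psi=0$, and so $\int e^{\kappa_1\alpha}\mathbb L^*\Psi=\int\Psi\,\mathbb We^{\kappa_1\alpha}$. The claim follows by addition.

Because $12\ne0$, linear combinations of \eqref{eq:sixteen} and \eqref{eq:twelve} now provide functions $f_1$ and $f_2$ with
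\begin{equation}\label{eq:orth}
\int\phi\,e^{-\beta X/\e}f_j\,dX=0\,,\qquad f_1\to S\ \text{ and }\ f_2\to\Sigma\ \text{ in }\cX_1\,.
\end{equation}

\paragraph{The KdV limit.}
From here on norms refer to $X$, and we divide $\mathbb L$ by $\e^4$. Then
$$\mathbb W=\p_XW^\sharp\p_X+\e^2\ell\,(b_0+b_1\p_X)\,,$$
with $b_0$ and $b_1$ bounded in $\cX_0$. The symbol of $\mathbb L_0$ is
$$D(\omega)=\e^{-2}\omega^2\big(c-\e^2\ell/\omega-s(\e\omega)\big)\big(c-\e^2\ell/\omega+s(\e\omega)\big)\,.$$
It tends locally uniformly to $\frac13\omega^2(4-\omega^2)-2\ell_*\omega$, where $\ell_*:=\frac16k_*(4-k_*^2)$. For $-1\le\re\omega<0$ we have $\re(-\ell/\omega)>0$, so that \eqref{eq:gap} yields
\begin{equation}\label{eq:D}
|D(\omega)|\ge C^{-1}|\omega|^2\min\{\e^{-2},1+|\omega|^2\}\,.
\end{equation}

Put $b:=(2-k)/2$, and define $p_1:=-\mathbb L_0^{-1}\mathbb We^{kX}$ in $H^\infty_b$. The product of $e^{kX}$ and a bounded element of $\cX_0$ has norm at most $Cb^{-1/2}$ in $H^1_b$. By \eqref{eq:D} and \eqref{eq:ell}, the operators $\mathbb L_0^{-1}\p_X$ and $\ell\,\mathbb L_0^{-1}$ map $H^1_b$ to $H^2_b$ with norm at most $Cb^{-1}$. Thus
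$$\|p_1\|_{2,b}\le C(2-k)^{-3/2}\,.$$
The remainder $p_2:=\phi-\mu(e^{kX}+p_1)\in H^\infty_b$ satisfies
\begin{equation}\label{eq:p2}
p_2=-\mathbb L_0^{-1}\mathbb W(\mu p_1+p_2)\,,
\end{equation}
and \eqref{eq:D} shows that $p_2\in H^\infty_1$. We put $\tilde\mu:=\mu/(2-k)^2$, and normalise $\phi$ by
$$|\tilde\mu|+\|p_2\|_{2,1}=1\,.$$
Then $\|\mu p_1\|_{2,b}\le C|\tilde\mu|(2-k)^{1/2}$, and $|\phi-\mu e^{kX}|\le Ce^{|X|}$.

The functions $\mathbb W(\mu p_1+p_2)$ are bounded in $H^0_{1/2}\cap H^0_{3/2}$. By \eqref{eq:D}, the operators $\mathbb L_0^{-1}:H^0_1\to H^2_1$ converge in norm to an operator that gains four derivatives. It follows from \eqref{eq:p2} that the functions $p_2$ are precompact in $H^2_1$. Along a subsequence, we therefore have $\tilde\mu\to\tilde\mu_*$, $\mu\to\mu_*=(2-k_*)^2\tilde\mu_*$, and $\phi\to\phi_*$ locally uniformly. If $\tilde\mu_*=0$, then $\phi_*=\lim p_2$ has norm one. Hence
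\begin{equation}\label{eq:nontrivial}
(\tilde\mu_*,\phi_*)\ne(0,0)\,.
\end{equation}
The function $\phi_*-\mu_*e^{k_*X}$ is bounded by $Ce^{|X|}$, and decays exponentially as $X\to+\infty$. Passing to the limit in \eqref{eq:scalar} and integrating once from $+\infty$, we obtain the linearised KdV equation
\begin{equation}\label{eq:lkdv}
\cM_0\,\p_X\phi_*=2\ell_*\phi_*\,.
\end{equation}

Next we pass to the limit in \eqref{eq:orth}. Since $\int|\phi|e^{-\beta X/\e}(1+|X|)e^{-2|X|}dX\le C$, we may replace $f_1$ and $f_2$ by their limits. Dominated convergence then applies, except to the term $\mu e^{kX}$ when $k_*=2$. For this term we use that $S\sim4e^{-2X}$ and $\Sigma\sim-4Xe^{-2X}$ as $X\to+\infty$, and that $\beta/\e=o(2-k)$. The result is
\begin{equation}\label{eq:limit}
\int\phi_*S\,dX=0\,,\qquad\int\phi_*\Sigma\,dX=\begin{cases}0&\text{if }k_*<2\,,\\4\tilde\mu_*&\text{if }k_*=2\,.\end{cases}
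\end{equation}

Suppose first that $0<k_*<2$. One checks by substitution that
$$\varphi_\omega:=e^{\omega X}\big(\tfrac\omega2-\tanh X\big)^2$$
solves \eqref{eq:lkdv} whenever $\omega(4-\omega^2)=6\ell_*$. This cubic has two positive roots, counted with multiplicity, and one root $\omega_-<-2$. The solutions of \eqref{eq:lkdv} that tend to zero at $+\infty$ are therefore the multiples of $\varphi_{\omega_-}$, which grows faster than $e^{2|X|}$ at $-\infty$. The solution $\phi_*-4\tilde\mu_*\varphi_{k_*}$ tends to zero at $+\infty$ and is bounded by $Ce^{|X|}$, so it vanishes. But $\varphi_{k_*}\ge0$, and the first relation in \eqref{eq:limit} forces $\tilde\mu_*=0$ and $\phi_*=0$.

Suppose next that $k_*\in\{0,2\}$. Then $\ell_*=0$, and \eqref{eq:lkdv} gives $\phi_*=\mu_*+\gamma S$ for some constant $\gamma$. We have
$$\int S=2\,,\qquad\int S^2=\tfrac43\,,\qquad\int\Sigma=\int S\Sigma=1\,.$$
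If $k_*=0$, then \eqref{eq:limit} reads $2\mu_*+\frac43\gamma=\mu_*+\gamma=0$, so that $\gamma=\mu_*=\tilde\mu_*=0$. If $k_*=2$, then $\mu_*=0$, and \eqref{eq:limit} gives first $\gamma=0$ and then $\tilde\mu_*=0$.

In all cases we contradict \eqref{eq:nontrivial}. Theorem \ref{thm:refl} is proved, and with it Theorem \ref{thm:main}.\hfill$\square$

\end{document}
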